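\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde O}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\eq}{\operatorname{eq}}

\title{Synchronizing random automata at the speed of a branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Martinsson proved that a uniformly random automaton with $n$ states and two letters typically has a synchronizing word of length $O(\sqrt{n\log n})$, while experiments put the shortest such word at about $2.5\sqrt n$. We show that, for every fixed $k\geq 2$, a random automaton with $k$ letters has with high probability a synchronizing word of length at most $(\pi+o(1))\sqrt{n/(2\ln k)}$. For two letters this is about $2.668\sqrt n$. The constant is exactly the threshold predicted by a first moment heuristic, although we do not prove a matching lower bound. The proof has two parts. First, the preimage of a random set can be made to grow at the full speed of a branching random walk. Second, many transitions are invisible to all words that avoid a short marker, and these can be used to make the current preimage random again.
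\end{abstract}

\section{Introduction}
An automaton $\cA=(Q,\Sigma,\delta)$ consists of a finite set of states $Q$, a finite alphabet $\Sigma$, and a map $\delta:Q\times\Sigma\to Q$. We write $xw$ for the state reached by reading the word $w$ from the state $x$. For $S\subseteq Q$ we put $Sw:=\{xw:x\in S\}$ and $w^{-1}S:=\{x:xw\in S\}$. The word $w$ is synchronizing if $|Qw|=1$. According to the \v{C}ern\'y Conjecture \cite{Cerny}, an automaton with $n$ states that has a synchronizing word has one of length at most $(n-1)^2$. The best published upper bound is cubic \cite{Shi19}.

Typical automata synchronize much faster. Let $Q=[n]$, let $\Sigma$ be a fixed alphabet of $k\geq2$ letters, two of which are called $a$ and $b$, and choose the $kn$ transitions independently and uniformly. Answering a question of Cameron \cite{Cam13}, Berlinkov \cite{Ber16} showed that a synchronizing word exists with high probability\footnote{That is, with probability tending to $1$ as $n\to\infty$.}. Its length was bounded by $O(n\log^3n)$ by Nicaud \cite{Nic19} and by $O(\sqrt n\log n)$ by Chapuy and Perarnau \cite{CP23}. Martinsson \cite{Mar23} then obtained $O(\varepsilon^{-1}\sqrt{n\log n})$ with probability $1-\varepsilon$.

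The published lower bound is of order $n^{1/3}$, see \cite{Mar23}, and the true order is conjectured to be $\sqrt n$ \cite[Conjecture 16]{Szy26}. For $k=2$, the experimental averages have been fitted by $1.95\,n^{0.55}$ \cite{ST11}, by $2.5\sqrt{n-5}$ \cite{KKS13}, and by $2.284\,n^{0.515}$ \cite{SZ22}. Thus the observed ratio to $\sqrt n$ is close to $2.5$ and slowly increasing, and it is natural to ask where it is heading.

In this paper, we prove that with high probability this ratio is at most
$$\frac{\pi}{\sqrt{2\ln k}}+o(1).$$
For $k=2$ the constant is $2.668\ldots$, which is within seven percent of the fit in \cite{KKS13}.

The two ends of our word, of total length $o(\sqrt n)$, are handled by the following results of Martinsson.

\begin{theorem}[{\cite[Theorem 3.1]{Mar23}}]\label{thm:aaa}
For all $i\geq1$, we have $\E|Qa^i|=O(n/i+\sqrt n)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{Mar23}}]\label{thm:pair}
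With high probability, any two states are sent to a common state by some word of length at most $3\log_2n$ in the letters $a$ and $b$.
\end{theorem}

The rest of the word is built from right to left, by growing a preimage. If $S$ is a set of $pn$ states chosen independently of the automaton, then $|a^{-1}S|$ has mean $pn$ and variance $np(1-p)$. As letters are added to the left of $w$, the sizes $|w^{-1}S|$ should therefore resemble a branching random walk with $k$ children and Gaussian steps. The maximum of such a walk advances by $\sqrt{2\ln k}$ standard deviations per generation \cite{Big76}. At that speed, going from $p=0$ to $p=1$ takes
$$\int_0^1\frac{n\,dp}{\sqrt{2\ln k}\,\sqrt{np(1-p)}}=\pi\sqrt{\frac{n}{2\ln k}}$$
letters. Our main theorem says that this can really be achieved.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, with high probability there is a word $w$ of length at most $(\pi+\varepsilon)\sqrt{n/(2\ln k)}$ such that $|Qw|=O(\sqrt n/\log^2n)$.
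\end{theorem}

Together with Theorem \ref{thm:pair}, this gives the announced bound.

\begin{corollary}\label{cor:main}
With high probability, a random automaton with $n$ states and $k$ letters has a synchronizing word of length at most
$$(\pi+o(1))\sqrt{\frac{n}{2\ln k}}.$$
\end{corollary}
\begin{proof}
Read the word from Theorem \ref{thm:main}, and then merge the remaining states two at a time using Theorem \ref{thm:pair}. This adds $O(\sqrt n/\log n)$ letters. As $\varepsilon>0$ is arbitrary, the statement follows.
\end{proof}

There are two obstacles to the argument sketched above. The first is that exponentially many words share only $kn$ transitions, so the steps of the walk are far from independent. In Sections \ref{sec:short} and \ref{sec:long} we show that they are at least nearly uncorrelated along a \emph{typical} word. In Section \ref{sec:select} an entropy argument shows that this is enough to find an \emph{exceptional} word that moves at full speed. The second obstacle is that, once a word has been chosen, the preimage is no longer independent of the automaton. In Section \ref{sec:grow} we restore independence at a negligible cost in length.

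Several of the tools are borrowed. Growing preimages is the classical extension method, see for instance \cite{Kar03}. The walk counting in Sections \ref{sec:short} and \ref{sec:long} adapts the trace method for random permutations \cite{BS87,Nica94,FJRST}. Related questions about several walks in a random automaton are studied in \cite{CP23,QS,Che26}. Section \ref{sec:select} uses planting \cite{AC08}, a spine computation \cite{Lyo97} and an interpolation argument \cite{CH06}.

Before turning to the proofs, let us explain heuristically why the constant should not be improvable. Suppose that all transitions were redrawn after every letter. A word of length $L$ would then synchronize when a Wright--Fisher population of size $n$ has a common ancestor within $L$ generations. For $L$ of order $\sqrt n$, Kingman's coalescent gives this probability as $\exp(-(\pi^2/2+o(1))n/L)$. Multiplying by $k^L$, the expected number of synchronizing words tends to zero below the length in Corollary \ref{cor:main}. This is not a proof for the actual model, where transitions are reused, and it says nothing about highly repetitive words. We leave the matching lower bound open.

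\begin{problem}
Is $\pi$ the smallest constant for which Corollary \ref{cor:main} holds?
\end{problem}

\section{Short words}\label{sec:short}

In this section, we collect three estimates for individual words. Let $A_w$ be the matrix with $A_w(x,x')=1$ if $xw=x'$, and $0$ otherwise. We think of a row vector $f$ as a distribution of mass on $Q$, which $w$ moves to $fA_w$. Norms without a subscript are Euclidean norms or the corresponding operator norms. If $F(w):=\max_x|w^{-1}\{x\}|$, then
$$\|fA_w\|^2\leq F(w)\|f\|^2\qquad\text{and}\qquad\|fA_w\|_\infty\leq F(w)\|f\|_\infty.$$
The length of the longest common suffix of two words is denoted by $\cs(w,w')$. The notation $\tO$ hides powers of $\log n$. We will twice use Burkholder's inequality \cite{Bur73}: for $q\geq2$, martingale differences satisfy $\|\sum_i\Delta_i\|_{L^q}^2\leq C_q\sum_i\|\Delta_i\|_{L^q}^2$.

All three estimates come from revealing walks that start at $j$ independent uniform states. A \emph{draw} is the choice of a starting state or the first look at a transition. It is a \emph{coincidence} if it gives a state that has been seen before. If there are at most $L$ draws, then
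\begin{equation}\label{eq:coinc}
\Pr(\text{there are at least $d$ coincidences})\leq(L^2/n)^d.
\end{equation}
The union of the walks is a labelled digraph with $j$ named starting points, and we call its isomorphism type the \emph{shape}. A shape with $V$ vertices and $E$ edges has $E+j-V$ coincidences, and occurs with probability $(1-O(V^2/n))\,n^{V-E-j}$.

\begin{lemma}\label{lem:fibre}
For every word $w$, we have $F(w)\leq(|w|+1)^2\log^4n$ with probability $1-n^{-\omega(1)}$.
\end{lemma}
\begin{proof}
Let $j=\lceil\log n\rceil$ and $L=j(|w|+1)$. If $j$ walks labelled $w$ end in the same state, then their shape is connected and has at least $j-1$ coincidences. By \eqref{eq:coinc}, $\E F(w)^j\leq n^j(L^2/n)^{j-1}\leq nL^{2j}$. Now apply Markov's inequality.
\end{proof}

In particular, this bound holds with high probability for all words in any given family of polynomial size.

\begin{lemma}\label{lem:inner}
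For every constant $C$, with high probability all words $w,w'$ of length at most $C\log n$ satisfy
$$\langle\one A_w,\one A_{w'}\rangle=(1+\cs(w,w'))\,n+O(n^{0.6}).$$
\end{lemma}
\begin{proof}
The left-hand side $X$ counts pairs $(x,x')$ with $xw=x'w'$. For such a pair, the shape has exactly one coincidence when it is a tree. The walks are then paths that share their last $d$ edges and are otherwise disjoint, where $0\leq d\leq\cs(w,w')$. Bounding all other shapes by \eqref{eq:coinc} gives $\E X=(1+\cs(w,w'))n+\tO(1)$.

Resampling one transition only affects walks that pass through it. By Lemma \ref{lem:fibre}, applied to the prefixes of $w$ and $w'$ before and after the resampling, this changes $X$ by $\tO(1)$ except with probability $n^{-\omega(1)}$. Hence the Doob martingale of $X$ has $kn$ differences, each of $L^q$-norm $\tO(1)$ for any fixed $q$. Burkholder's inequality gives $\|X-\E X\|_{L^q}=\tO(\sqrt n)$. Taking $q$ large, we can use Markov's inequality and a union bound over the $n^{O(1)}$ pairs of words.
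\end{proof}

Let $\eq(w,w')$ denote the number of states $x$ with $xw=xw'$. The next lemma holds over any alphabet, and says that the moments of this number only depend on the ends of the two words.

\begin{lemma}\label{lem:eq}
Fix $j\geq1$. Let $w,w'$ have length $O(\log n)$, let $d_1$ and $d_2$ be the lengths of their longest common prefix and suffix, and assume that $d_1+d_2<\min(|w|,|w'|)$. Then
$$\E\,\eq(w,w')^j=\phi_j(d_1,d_2)+\tO(1/n),$$
where $\phi_j(d_1,d_2)=\tO(1)$ depends only on $j,d_1,d_2$.
\end{lemma}
\begin{proof}
The expectation is $n^j$ times the probability that $j$ uniform states all satisfy $xw=xw'$. Read both words from each of them. Every component of the shape contains two different walks with the same ends, and hence a cycle, which need not be directed. So there are at least $j$ coincidences, with equality exactly when every component has a single cycle. By \eqref{eq:coinc}, the other shapes contribute $\tO(1/n)$. Each shape with $j$ coincidences contributes $1-\tO(1/n)$, and it remains to count these shapes.

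Consider a component with a single cycle. If the cycle were directed, two walks with the same ends could only differ in how often they go around it. One of the words would then arise from the other by inserting a factor, contrary to the assumption on $d_1+d_2$. So the component has no directed cycle. The two walks from a starting state are therefore paths. They agree for $d_1$ steps, split, meet again so as to form the cycle, and then share their last $d$ edges, for some $0\leq d\leq d_2$.

The cycle has a unique source, namely the state where the paths split. Hence all starting states of the component reach this state after $d_1$ steps, and these initial paths form a tree. The shape is thus described by how the $j$ starting states merge during the first $d_1$ steps, together with one number $d\in\{0,\dots,d_2\}$ for each resulting class. Conversely, every such description gives a shape of the required kind. Their number is $\tO(1)$ and depends only on $j,d_1,d_2$.
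\end{proof}

\section{Long random words}\label{sec:long}

In this section, we describe how a random word of length almost $\sqrt n$ moves mass around. Fix a large constant $m$. A \emph{block} is a word of length $m$ that begins with $a$, and $\cB$ is the set of all $k^{m-1}$ blocks. A \emph{block word} is a concatenation of blocks, and random block words have independent uniform blocks. The purpose of the initial $a$ is that block words never contain $b^m$. Implicit constants may depend on $k$ and $m$, except in the notation $O_k$. We put
$$R:=\lceil e^{\sqrt{\log n}}\rceil,\qquad N:=\lceil\sqrt n/R\rceil,\qquad t:=mN,\qquad\ell:=\lceil n^{1/20}\rceil,\qquad v:=a^\ell.$$
Note that $R=n^{o(1)}$, but that $R$ exceeds every power of $\log n$. We also put $i_1:=\lceil5\log_2n\rceil$ and $i_0:=300\,i_1$.

Let $\rho$ be a stationary distribution of the Markov chain on $Q$ that reads one random block in each step. For a block word $w$, define
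$$\mu_w:=n\rho A_wA_v.$$
This vector is non-negative and has total mass $n$. Let $u=\beta_N\cdots\beta_1$ be a random word of $N$ blocks, numbered from the right, and let $u_i:=\beta_i\cdots\beta_1$. For $\beta\in\cB$, put
$$g_\beta:=n\rho A_\beta-n\rho,\qquad\nu_{i,\beta}:=\mu_{\beta u_{i-1}}-\mu_{u_{i-1}}=g_\beta A_{u_{i-1}v},\qquad\nu_i:=\nu_{i,\beta_i}.$$
By stationarity, the average of $g_\beta$ over $\beta$ is zero. Hence $(\mu_{u_i})_i$ is a martingale with differences $\nu_i$.

To describe the covariances, let $x,x'$ be independent random block words that are infinite to the left, and define $\kappa(w,w'):=\E\cs(xw,x'w')$ for block words $w,w'$. The law of $\cs(x,x')$ is the same for every fixed $x'$. Writing $\bar\kappa\leq2$ for its mean, we get for all block words $w$ and blocks $\beta,\beta'$ that
\begin{equation}\label{eq:kappa}
\kappa(\emptyset,w)=\bar\kappa,\qquad
\kappa(\beta,w\beta')=\begin{cases}\cs(\beta,\beta')&\text{if }\beta\neq\beta',\\ m+\bar\kappa&\text{if }\beta=\beta'.\end{cases}
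\end{equation}

\begin{theorem}\label{thm:geom}
With high probability, the automaton has the following properties, where expectations are over $u$. Uniformly in $i_0<i\leq N$ and $\beta,\beta'\in\cB$,
\begin{enumerate}[(a)]
\item $\E\big(\langle\nu_{i,\beta},\nu_{i,\beta'}\rangle-(\kappa(\beta,\beta')-\bar\kappa)n\big)^2=o(n^2)$,
\item $\E\langle\nu_{i,\beta},\mu_u-\mu_{u_i}\rangle^2=o(n^2)$,
\item $\E\big|\|\mu_u\|^2-nt\big|=o(nt)$ and $\E\|\mu_u\|_4^4=\tO(nN^3)$.
\end{enumerate}
\end{theorem}

These words are too long for \eqref{eq:coinc} to be of use. Instead we show that, after $i_0$ random blocks, a tuple of states has forgotten everything except which of its entries are equal. For $j\in\{1,2,4\}$, let $\Phi:=|\cB|^{-1}\sum_\beta A_\beta^{\otimes j}$ be the transition matrix of $j$ states that read the same random block. For a partition $\sigma$ of $[j]$, let $1_\sigma$ be the indicator function of the tuples in $Q^j$ that are constant on each part of $\sigma$.

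\begin{proposition}\label{prop:tuple}
With high probability, for all $i\geq i_0$ and all $\varphi:Q^j\to[-1,1]$ there are numbers $c_\sigma=O(1)$ such that
$$\Big\|\Phi^i\varphi-\sum_\sigma c_\sigma\Phi^{i_0}1_\sigma\Big\|_\infty=O(n^{-30}).$$
If $\varphi=A_v^{\otimes j}1_\tau$ for a partition $\tau$, and $i\leq N$, then $c_\tau=1+\tO(N/n)$ and $c_\sigma=\tO(N/n)$ for $\sigma\neq\tau$.
\end{proposition}
\begin{proof}
Let $B$ be the number of partitions of $[j]$. Let $*$ be a new letter with independent uniform transitions, and let $J:=\E A_*^{\otimes j}$. A row of $J$ depends only on which entries of the tuple are equal, so $J$ has rank at most $B$. We compare
$$M:=\Phi^{2i_1},\qquad M^2,\qquad\text{and}\qquad M_0:=\Phi^{i_1}J\Phi^{i_1}.$$
Each is an average of $A_w^{\otimes j}$ over random words that begin and end with $i_1$ independent random blocks. The Frobenius inner product of $A_w^{\otimes j}$ and $A_{w'}^{\otimes j}$ is $\eq(w,w')^j$. Hence the expected inner product of any two of the three matrices is $\E\,\eq(w,w')^j$ for independent words $w,w'$, where each word uses its own copy of $*$.

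With probability at least $1-2n^{-5}$, the two words differ both within their first and within their last $i_1$ blocks. Then Lemma \ref{lem:eq} applies, and these blocks determine $d_1$ and $d_2$. The remaining event contributes $O(n^{j-5})$. So all the expected inner products equal the same number $\tO(1)$, up to an error $\tO(1/n)$. Expanding the squared Frobenius norms and using Markov's inequality, we get with high probability that
$$\|M-M_0\|\leq n^{-1/3},\qquad\|M^2-M_0\|\leq n^{-1/3},\qquad\|M\|=\tO(1).$$

Let $D:=M^2-M$, so that $(2M-I)^2=I+4D$. Define, by the binomial series,
$$P:=\tfrac12\big(I+(2M-I)(I+4D)^{-1/2}\big).$$
Then $P^2=P$, the matrix $P$ commutes with $\Phi$, and $\|P-M\|=\tO(n^{-1/3})$. As $\|P-M_0\|<1$, the range of $P$ meets the kernel of $M_0$ trivially, so $P$ has rank at most $B$. Moreover, $M(I-P)=(M-P)(I-P)$ has norm at most $n^{-1/4}$, and its $150$th power is $\Phi^{i_0}(I-P)$. Since $\Phi$ is stochastic, it follows that
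\begin{equation}\label{eq:fast}
\|\Phi^i(I-P)\varphi\|_\infty\leq n^{-30}\qquad\text{whenever $i\geq i_0$ and $\|\varphi\|_\infty\leq1$.}
\end{equation}

It remains to identify the range of $P$. Split $Q^j$ into $B$ classes according to exactly which entries are equal. Let $e$ be the matrix whose columns are the indicators of these classes, and $U$ the matrix whose rows are the uniform distributions on them. A tuple can only change class through a coincidence. Thus \eqref{eq:coinc} and Markov's inequality show that, with high probability,
$$U\Phi^{i_0}e=I+\tO(1/n),\qquad U\Phi^{i_0+1}e=I+\tO(1/n),\qquad U\Phi^{i_0}A_v^{\otimes j}e=I+\tO(\ell^2/n).$$
Put $H:=\Phi^{i_0}Pe$. By \eqref{eq:fast} we have $UH=I+\tO(1/n)$, so the $B$ columns of $H$ form a basis of the range of $P$. A vector $\psi$ in this range has coordinates $(UH)^{-1}U\psi$. For $\psi=\Phi^iP\varphi$ these are bounded. By \eqref{eq:fast}, this proves the first statement with the columns of $e$ in place of the functions $1_\sigma$.

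In the same way, $\Phi H=H\Lambda$ and $\Phi^{i_0}PA_v^{\otimes j}e=H\Lambda'$, where $\Lambda=I+\tO(1/n)$ and $\Lambda'=I+\tO(\ell^2/n)$. Hence, for $i_0\leq i\leq N$,
$$\Phi^iPA_v^{\otimes j}e=H\Lambda^{i-i_0}\Lambda'=H\big(I+\tO(N/n)\big).$$
Both statements follow, as the functions $1_\sigma$ and the columns of $e$ are related by a fixed invertible matrix.
\end{proof}

\begin{corollary}\label{cor:hash}
With high probability the following holds. Let $w$ be a random word of $i\geq i_0$ blocks, and let $c$ be a random word of $i_0$ blocks. Let $f,f'$ be any vectors whose entries sum to zero.
\begin{enumerate}[(i)]
\item For all $x\in Q$ and $S\subseteq Q$, we have $\Pr(xw\in S)=\rho(S)+O(n^{-30})$. Moreover, $\|\rho\|_\infty=\tO(1/n)$.
\item We have $\E\|fA_w\|^2=\tO(\|f\|^2)$, and $\E\langle fA_w,\varphi\rangle^2=\tO(\|f\|^2\|\varphi\|_\infty^2)$ for all $\varphi:Q\to\mathbb R$.
\item If $i\leq N$, then for all real $\alpha$,
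\begin{align*}
\E\big(\langle fA_{wv},f'A_{wv}\rangle-\alpha\big)^2&\leq\E\big(\langle fA_c,f'A_c\rangle-\alpha\big)^2+\tO(N/n)\big(\|f\|^2\|f'\|^2+\alpha^2\big),\\
\E\|fA_{wv}\|_4^4&\leq\E\|fA_c\|_4^4+\tO(N/n)\|f\|^4.
\end{align*}
\end{enumerate}
\end{corollary}
\begin{proof}
For $j=1$, the proposition says that $\Pr(xw\in S)$ is constant in $x$ up to $O(n^{-30})$, and averaging over $\rho$ identifies the constant. In particular,
\begin{equation}\label{eq:rho}
n\rho=\E\,\one A_c+O(n^{-29})
\end{equation}
in each entry, so Lemma \ref{lem:fibre} completes the proof of (i).

For vectors $f_1,\dots,f_j$ with zero sums, we have
$$(f_1\otimes\dots\otimes f_j)\Phi^{i_0}1_\sigma=\E\prod_{Z\in\sigma}\ \sum_{x\in Q}\ \prod_{s\in Z}(f_sA_c)(x).$$
This vanishes if $\sigma$ has a singleton. Otherwise its absolute value is at most $\E\prod_s\|f_sA_c\|=\tO(\prod_s\|f_s\|)$. Now (ii) follows from the proposition with $j=2$, applied to the indicator of the diagonal and to $\varphi\otimes\varphi$. For the first bound in (iii), expand the square and use $\tau=12|34$ and $\tau=12$. For the second, use $\tau=1234$.
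\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
By \eqref{eq:rho} and Lemma \ref{lem:inner}, all block words $w,w',c$ of length $O(\log n)$ satisfy
$$\langle n\rho A_{wc},n\rho A_{w'c}\rangle=(1+|c|+\kappa(w,w'))\,n+O(n^{0.6}).$$
Here, replacing $i_0$ random blocks by infinitely many changes the expected common suffix by $\tO(2^{-i_0})$. Taking differences and using \eqref{eq:kappa}, we obtain
\begin{align}
\langle g_\beta A_c,g_{\beta'}A_c\rangle&=(\kappa(\beta,\beta')-\bar\kappa)\,n+O(n^{0.6}),\label{eq:same}\\
\langle g_\beta A_c,g_{\beta''}A_{w\beta'c}\rangle&=O(n^{0.6}).\label{eq:cross}
\end{align}
Note also that $g_\beta$ sums to zero and that $\|g_\beta\|_\infty=\tO(1)$. By \eqref{eq:same} and Corollary \ref{cor:hash}(iii), the expectation in (a) is $\tO(nN)$.

For (b), let $i'>i$ and $w:=\beta_{i'-1}\cdots\beta_{i+1}$. Then $\nu_{i'}=f'A_{u_{i-1}v}$, where $f':=g_{\beta_{i'}}A_{w\beta_i}$ is independent of $u_{i-1}$. We have $\E\|f'\|^2=\tO(n)$, by Lemma \ref{lem:fibre} if $w$ has fewer than $i_0$ blocks and by Corollary \ref{cor:hash}(ii) otherwise. Thus Corollary \ref{cor:hash}(iii) gives
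$$\E\langle\nu_{i,\beta},\nu_{i'}\rangle^2\leq\E\langle g_\beta A_c,f'A_c\rangle^2+\tO(nN).$$
If $w$ has fewer than $i_0$ blocks, the first term is $O(n^{1.2})$ by \eqref{eq:cross}. Otherwise, write the inner product as $\langle g_{\beta_{i'}}A_w,\varphi\rangle$, where $\varphi(x):=(g_\beta A_c)(x\beta_ic)=\tO(1)$. The first term is then $\tO(n)$ by Corollary \ref{cor:hash}(ii). Since the $\nu_{i'}$ are martingale differences, we conclude that
$$\E\langle\nu_{i,\beta},\mu_u-\mu_{u_i}\rangle^2=\sum_{i'>i}\E\langle\nu_{i,\beta},\nu_{i'}\rangle^2=\tO(nN^2)=o(n^2).$$

For (c), Lemma \ref{lem:fibre} shows that $\|\mu_{u_i}\|_\infty=\tO(\ell^2)$ for $i\leq i_0$. In particular, $\|\mu_{u_{i_0}}\|^2=o(nt)$. The first claim now follows from (a), (b) and the identity
$$\|\mu_u-\mu_{u_{i_0}}\|^2=\sum_{i>i_0}\Big(\|\nu_i\|^2+2\langle\nu_i,\mu_u-\mu_{u_i}\rangle\Big).$$
Finally, $\E\|\nu_i\|_4^4=\tO(nN)$ for all $i$. For $i\leq i_0$ this holds because $\ell^8\leq N$, and for $i>i_0$ it follows from Corollary \ref{cor:hash}(iii). Burkholder's inequality, applied in each coordinate, gives $\E\|\mu_u-\mu_\emptyset\|_4^4=O(N\sum_i\E\|\nu_i\|_4^4)=\tO(nN^3)$.
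\end{proof}

\section{Choosing the best word}\label{sec:select}

In this section, we show that some word sends as much mass into a random set as the branching random walk predicts. We fix an automaton with the properties in Theorem \ref{thm:geom}, and put $\lambda:=\sqrt{2\ln k}$.

\begin{theorem}\label{thm:select}
Let $\cU$ contain all but a $1/\log n$ fraction of the words of $N$ blocks. Let $(\xi_x)_{x\in Q}$ be independent Bernoulli variables with mean $p$, where $\min(p,1-p)\geq\log^{-5}n$. With probability $1-\tO(N^{-1/2})$,
$$\max_{u\in\cU}\langle\mu_u,\xi\rangle\geq pn+\big(\lambda-O_k(m^{-1/4})\big)\,t\sqrt{np(1-p)}.$$
\end{theorem}

By Theorem \ref{thm:geom}(c), after discarding a further $o(1)$ fraction of the words we may assume that
\begin{equation}\label{eq:typical}
\|\mu_u\|^2=(1+o(1))nt\quad\text{and}\quad\|\mu_u\|_4^4=\tO(nN^3)\qquad\text{for all }u\in\cU.
\end{equation}
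We first treat a Gaussian version of the problem. Write $h_w:=\mu_w/\sqrt n$, and let $\gamma$ be a standard Gaussian vector in $\mathbb R^Q$.

\begin{proposition}\label{prop:gauss}
We have $\E\max_{u\in\cU}\langle h_u,\gamma\rangle\geq(\lambda-O_k(m^{-1/4}))\,t$.
\end{proposition}

The idea is to plant a good word. Let $u$ be uniform among all words of $N$ blocks, and let
$$Y:=\lambda h_u+\gamma.$$
If $u$ can almost be recovered from $Y$, then the choice of $u$ pays for almost all of the shift, and $Y$ is close to $\gamma$ in relative entropy. The point is that $u$ can be recovered one block at a time, which only requires the estimates for typical words from the previous section.

\begin{lemma}\label{lem:decode}
The conditional entropy of $u$ given $Y$ is $O_k(N\sqrt m)$.
\end{lemma}
\begin{proof}
By the chain rule, it suffices to show that $H(\beta_i\mid Y,u_{i-1})=O_k(\sqrt m)$ uniformly in $i>i_0$. From $Y$ and $u_{i-1}$ we can compute
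$$Z_\beta:=\frac1{\sqrt n}\langle\nu_{i,\beta},Y-\lambda h_{u_{i-1}}\rangle,\qquad\beta\in\cB.$$
Given $u$, this is a Gaussian vector with means $\lambda\langle\nu_{i,\beta},\nu_i+\mu_u-\mu_{u_i}\rangle/n$ and covariances $\langle\nu_{i,\beta},\nu_{i,\beta'}\rangle/n$. By Theorem \ref{thm:geom}(a) and (b), the pair $(\beta_i,Z)$ converges in distribution, uniformly in $i$, to a pair $(\beta_*,Z^*)$. Given $\beta_*$, the vector $Z^*$ is Gaussian with means $\lambda(\kappa(\beta,\beta_*)-\bar\kappa)$ and covariances $\kappa(\beta,\beta')-\bar\kappa$.

Consider the probability vector
$$q_Z(\beta):=\frac1{2|\cB|}+\frac{e^{\lambda Z_\beta}}{2\sum_{\beta'}e^{\lambda Z_{\beta'}}}.$$
The conditional entropy is at most $-\E\ln q_Z(\beta_i)$. Since $\ln q_Z(\beta)$ is bounded and continuous in $Z$, we may pass to the limit and get
\begin{equation}\label{eq:entropy}
H(\beta_i\mid Y,u_{i-1})\leq\ln2+o(1)+\E\ln\sum_\beta\exp\big(\lambda(Z^*_\beta-Z^*_{\beta_*})\big).
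\end{equation}

Adding the same variable to all entries of $Z^*$ does not change the right-hand side. So we may take $Z^*_\beta=\lambda\kappa(\beta,\beta_*)+G_\beta$, where $G$ is centred with covariance $\kappa$. By \eqref{eq:kappa}, $G$ is a branching random walk. Indeed, attach an independent standard Gaussian variable to each word of length $1,\dots,m-1$, and one of variance $1+\bar\kappa$ to each block, and let $G_\beta$ be the sum over the suffixes of $\beta$.

Condition on $\beta_*$ and on the variables attached to its suffixes. Let $V_d$ be the sum of those attached to suffixes longer than $d$. There are at most $k^{m-d}$ blocks $\beta\neq\beta_*$ with $\cs(\beta,\beta_*)=d$. For each of them, the term in \eqref{eq:entropy} has conditional expectation
$$\exp\big(-\lambda^2(m+\bar\kappa-d)/2-\lambda V_d\big)\leq k^{-(m-d)}e^{-\lambda V_d}.$$
By Jensen's inequality and Doob's maximal inequality, the expectation in \eqref{eq:entropy} is at most
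$$\E\ln\Big(1+\sum_{d=0}^{m-2}e^{-\lambda V_d}\Big)\leq\ln m+\lambda\,\E\max_d|V_d|=O_k(\sqrt m).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Let $\mathcal D$ be the relative entropy of the law of $Y$ with respect to the law of $\gamma$. Given $u$, the corresponding relative entropy is $\lambda^2\|h_u\|^2/2$. Its average equals $\mathcal D$ plus the mutual information of $u$ and $Y$. By Theorem \ref{thm:geom}(c) and Lemma \ref{lem:decode},
$$\mathcal D=(1+o(1))\,t\ln k-N(m-1)\ln k+H(u\mid Y)=O_k(t/\sqrt m).$$
For any $L$-Lipschitz function $\Psi$, the Gaussian transportation inequality gives $\E\Psi(Y)-\E\Psi(\gamma)\leq L\sqrt{2\mathcal D}$, see \cite[Chapter 8]{BLM}. We apply this to $\Psi(y):=\max(0,\max_{u'\in\cU}\langle h_{u'},y\rangle)$, for which $L\leq\sqrt{2t}$ by \eqref{eq:typical}. Using the planted word whenever it lies in $\cU$, we see that $\E\Psi(Y)\geq(1-o(1))\lambda t$. Hence $\E\Psi(\gamma)\geq(\lambda-O_k(m^{-1/4}))t$. Removing the $0$ from the maximum costs only $O(\sqrt t)$.
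\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:select}]
Let $\eta_x:=(\xi_x-p)/\sqrt{p(1-p)}$, and note that $|\eta_x|=\tO(1)$. Since $\mu_u$ has total mass $n$, we need a lower bound on $X:=\max_{u\in\cU}\langle h_u,\eta\rangle$. By \eqref{eq:typical} and the Efron--Stein inequality for maxima \cite[Chapter 3]{BLM}, the variance of $X$ is $\tO(N)$. So $X\geq\E X-N^{3/4}$ with probability $1-\tO(N^{-1/2})$. It remains to show that $\E X$ is within $o(N)$ of the expectation in Proposition \ref{prop:gauss}.

First, we truncate. Let $f_u(x):=\min(h_u(x),R^{-1/2})$. By \eqref{eq:typical} we have $\|h_u\|_4^4=\tO(N/R^2)$, and therefore
$$\|h_u-f_u\|_1=\tO(N/\sqrt R)\qquad\text{and}\qquad\|h_u-f_u\|^2=\tO(N/R).$$
Replacing $h_u$ by $f_u$ changes $X$ by $o(N)$. It changes the expected Gaussian maximum by at most $\sqrt{2\ln|\cU|}\max_u\|h_u-f_u\|=o(N)$.

Second, we interpolate. Let $\theta:=\log n$ and
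$$\Psi(y):=\frac1\theta\ln\sum_{u\in\cU}e^{\theta\langle f_u,y\rangle}.$$
This is within $\ln|\cU|/\theta=o(N)$ of $\max_u\langle f_u,y\rangle$. Let $W_y(u)$ be the probability vector proportional to $e^{\theta\langle f_u,y\rangle}$. Then $|\partial_x^3\Psi(y)|=O(\theta^2M_x(y))$, where $M_x(y):=\sum_uW_y(u)f_u(x)^3$. Due to the truncation, changing one entry of $y$ by $\tO(1)$ changes each weight by a factor $1+o(1)$.

For $y=\sqrt s\,\eta+\sqrt{1-s}\,\gamma$, we have
$$\frac d{ds}\E\Psi(y)=\frac12\sum_x\E\Big[\partial_x\Psi(y)\Big(\frac{\eta_x}{\sqrt s}-\frac{\gamma_x}{\sqrt{1-s}}\Big)\Big].$$
By Gaussian integration by parts, the term with $\gamma_x$ equals $\E\partial_x^2\Psi(y)$. By Taylor expansion around $\eta_x=0$, the term with $\eta_x$ equals $\E\partial_x^2\Psi(y)+\tO(\E M_x(y))$. Since
$$\sum_xM_x(y)\leq R^{-1/2}\max_u\|f_u\|^2=O(N/\sqrt R),$$
we conclude that $\E\Psi(\eta)-\E\Psi(\gamma)=o(N)$.
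\end{proof}

\section{Growing a preimage}\label{sec:grow}

In this section, we prove Theorem \ref{thm:main}. We will apply Theorem \ref{thm:select} in up to $R$ rounds, and each round needs a new random set. We obtain these sets from transitions that no other round can see.

For $1\leq r\leq R$, the \emph{marker} $z_r$ consists of $b^m$, then the $\lceil\log_2R\rceil$ binary digits of $r-1$, each written as $aa$ or $ab$, and finally an $a$. All markers have the same length $h=O(\sqrt{\log n})$. Let $y_r$ consist of $\lceil n^{1/200}\rceil$ copies of $z_r$, and let $L=n^{1/200+o(1)}$ be its length. The words we read will be factors of concatenations of blocks, powers of $a$, and words $vy_r$. In such a word, $b^m$ only appears at the start of a copy of a marker.

Let $W:=\{1,\dots,\lfloor n/2\rfloor\}$. A state is \emph{$r$-marked} if it is the end of a walk labelled $z_r$ in which every state after the first lies in $W$ and has exactly one incoming transition. A $b$-transition is \emph{$r$-reserved} if it starts in an $r$-marked state and ends outside $W$. Following the unique incoming transitions backwards gives the following.

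\begin{fact}\label{fact:marker}
A walk that starts outside $W$, or has already made $h$ steps, can only use an $r$-reserved transition immediately after reading $z_r$.
\end{fact}

Reveal which transitions end in $W$, and where they end. This determines which transitions are reserved. Reveal next all other transitions that are not reserved. Given this information, the reserved transitions have independent uniform targets in $Q\setminus W$.

Let $I:=Qv$. By Theorem \ref{thm:aaa}, with high probability $|I|\leq n\log n/\ell$. For $q\in I$, let $e_r(q)$ be the first reserved transition used when reading $y_r$ from $q$, if there is one. It is $r$-reserved by Fact \ref{fact:marker}, since $q$ is the end of a walk labelled $v$. Let $G_r$ be the set of $q\in I$ for which $e_r(q)$ exists and is not equal to $e_r(q')$ for any other $q'\in I$. Put $E_r:=\{e_r(q):q\in G_r\}$. All these sets are determined by the revealed information.

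\begin{lemma}\label{lem:hit}
With high probability, for each $r\leq R$ there are at most $n^{1-1/300}$ states $x$ with $xv\notin G_r$.
\end{lemma}
\begin{proof}
Fix $x$ and $r$. We first bound the probability that $e_r(xv)$ does not exist. Reveal the walk from $x$ labelled $vy_r$. It has a coincidence with probability $O(\ell^2/n)$, and until then it is a sequence of independent uniform states. Call a copy of $z_r$, other than the last one, a \emph{candidate} if its $h$ steps all end in $W$ and the following step does not. This has probability at least $3^{-h-1}=n^{-o(1)}$, independently for every second copy. So with probability $1-O(\ell^2/n)$, there is no coincidence and there are at least $n^{1/200-o(1)}$ candidates.

Given such a walk, the $h$ states of a candidate receive no other transition with probability at least $(1-h/n)^{kn}=n^{-o(1)}$. In that case the following step is reserved. These events are pairwise negatively correlated, so Chebyshev's inequality shows that $e_r(xv)$ exists with probability $1-n^{-1/200+o(1)}$.

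Next, condition on the $a$-transitions. We may assume that $|I|\leq n\log n/\ell$ and that $F(a^i)=\tO(1)$ for $i\leq h$. If $e_r(q)=e_r(q')$ for distinct $q,q'\in I$, then the two walks labelled $y_r$ share a $b$-transition. The walks begin with different $b$-transitions, and until some $b$-transition is repeated, each $b$-step has a fresh uniform target. The run of at most $h$ letters $a$ that follows takes this target into a given set of $2L$ states with probability $\tO(L/n)$. So a repetition has probability $\tO(L^2/n)$. Summing over $q'$, the transition $e_r(xv)$ is shared with probability $\tO(L^2/\ell)\leq n^{-1/30}$.

The lemma follows from Markov's inequality and a union bound over the $n^{o(1)}$ values of $r$.
\end{proof}

Let $\cA_0$ be our random automaton. Obtain $\cA_r$ from $\cA_{r-1}$ by giving the transitions in $E_r$ new independent uniform targets in $Q\setminus W$. Every $\cA_r$ is uniformly distributed, and all of them have the same reserved transitions. We will find the required word in $\cA_R$.

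From now on we fix $\cA_0$. We assume that it satisfies Theorem \ref{thm:geom}, Corollary \ref{cor:hash}, Lemma \ref{lem:hit}, the bound on $|I|$, and the bound in Lemma \ref{lem:fibre} for all factors of the words $y_r$. The objects $\rho$, $\mu_u$, $A_w$ and $F(w)$ refer to $\cA_0$. Let $K$ be the support of $\rho$. It is closed under block words, and each of its states is the end of arbitrarily long walks labelled by block words. Fact \ref{fact:marker} therefore has the following consequence in all our automata.
\begin{quote}
$(\dagger)$ If one of our words does not contain $z_r$, then it uses no $r$-reserved transition when read from $I$ or from $Q\setminus W$. The same holds from $K$ if the word begins with $a$.
\end{quote}

Put $w_0:=a^{\lceil\sqrt n/\log n\rceil}$ and $\varepsilon_n:=\log^{-4}n$. By Theorem \ref{thm:aaa}, we may assume that $|Qw_0|\leq\sqrt n\log^2n$. Let $T$ consist of the $\lceil\sqrt n/\log^2n\rceil$ states with the largest mass under $\rho A_{w_0}$. We will construct words
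$$w_r=u^{(r)}\,v\,y_r\,c_r\,w_{r-1},$$
where $u^{(r)}$ has $N$ blocks and $c_r$ has $i_0$ blocks, and keep track of
$$S_r:=\{x\in K:xw_r\in T\text{ in }\cA_r\}\qquad\text{and}\qquad p_r:=\rho(S_r).$$
By the choice of $T$ we have $p_0\geq\varepsilon_n$. By $(\dagger)$, the word $w_r$ sends $S_r$ into $T$ in every later automaton as well.

\begin{proposition}\label{prop:round}
Condition on $\cA_0,\dots,\cA_{r-1}$ and $w_{r-1}$, and suppose that $p:=p_{r-1}$ lies in $[\varepsilon_n,1-\varepsilon_n]$. With probability $1-\tO(N^{-1/2})$, one can choose $c_r$ and $u^{(r)}$ so that
$$p_r\geq p+\big(\lambda-O_k(m^{-1/4})\big)\,t\sqrt{p(1-p)/n}.$$
\end{proposition}
\begin{proof}
Write $S:=S_{r-1}$. We choose $c_r$ before looking at the new targets. For $1\leq s\leq L$, let $\zeta_s$ be the law of the end of the walk in $\cA_0$ that starts uniformly in $Q\setminus W$ and reads the letters of $y_r$ after position $s$. Then $\|\zeta_s-\rho\|^2=\tO(L^2/n)$.

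Let $c$ be a random word of $i_0$ blocks. By Corollary \ref{cor:hash}(ii) and a union bound, with probability $1-\tO(L^3R^4/n)$ we have
$$|(\zeta_sA_c)(S)-(\rho A_c)(S)|\leq R^{-2}\qquad\text{for all }s.$$
Moreover, $(\rho A_c)(S)$ lies in $[0,1]$ and has mean $p$, so it is at least $p-R^{-2}$ with probability at least $R^{-2}/2$. We can thus fix $c_r$ such that $(\zeta_sA_{c_r})(S)\geq p-2R^{-2}$ for all $s$.

Let $q\in G_r$, and suppose that $e_r(q)$ is first used at position $s$ of $y_r$. Start at its new target and read the rest of $y_rc_r$ in $\cA_0$. Say that $q$ \emph{succeeds} if this walk avoids $E_r$ and ends in $S$. By $(\dagger)$, the walk is then the same in $\cA_r$, so $y_rc_r$ sends $q$ into $S$ in $\cA_r$.

The walk can only meet $E_r$ while reading $y_r$, which happens with probability at most
$$L\cdot|I|\cdot\tO(L^2/n)\leq R^{-2}.$$
Different states of $G_r$ use different new targets. Hence they succeed independently, each with probability at least $p':=p-3R^{-2}$. We can therefore couple the new targets with independent Bernoulli variables $(\xi_x)_{x\in Q}$ of mean $p'$, in such a way that every $q\in G_r$ with $\xi_q=1$ succeeds.

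By $(\dagger)$, a word $uv$ with $u$ a block word acts on $K$ in the same way in $\cA_0$ and $\cA_r$. So the choice $u^{(r)}=u$ gives
$$np_r\geq\langle\mu_u,\xi\rangle-\mu_u(Q\setminus G_r).$$
By stationarity, Corollary \ref{cor:hash}(i) and Lemma \ref{lem:hit}, the average of $\mu_u(Q\setminus G_r)$ over $u$ is
$$n\rho(\{x:xv\notin G_r\})=\tO(n^{1-1/300}).$$
We may thus apply Theorem \ref{thm:select} to the set $\cU$ of words with $\mu_u(Q\setminus G_r)\leq n/R^2$, which does not depend on $\xi$. This gives
$$p_r\geq p-4R^{-2}+\big(\lambda-O_k(m^{-1/4})\big)\,t\sqrt{p'(1-p')/n}.$$
Since $t/\sqrt n\geq1/R$ and $p(1-p)\geq\varepsilon_n/2$, the errors of order $R^{-2}$ are negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:round} repeatedly until $p_r>1-\varepsilon_n$. With probability $1-\tO(RN^{-1/2})=1-o(1)$, none of the first $R$ rounds fails. The guaranteed increase in a round is $O(1/R)=o(\varepsilon_n)$, and the derivative of $\arcsin\sqrt p$ is $1/(2\sqrt{p(1-p)})$. Hence each round increases $\arcsin\sqrt{p_r}$ by at least
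$$\big(\lambda-O_k(m^{-1/4})\big)\frac t{2\sqrt n}.$$
This angle never exceeds $\pi/2$, so we stop after
$$r\leq\big(1+O_k(m^{-1/4})\big)\frac{\pi\sqrt n}{\lambda t}$$
rounds. For large $m$ this is less than $R$, because $t\geq m\sqrt n/R$. Each round adds $t+\ell+L+mi_0=(1+o(1))t$ letters, and therefore
$$|w_r|\leq\big(1+O_k(m^{-1/4})\big)\frac{\pi\sqrt n}\lambda.$$

It remains to move most of the states of $Qw_0$ into $S_r$. Let $c$ be a random word of $i_0$ blocks. As $Qw_0\subseteq I$, the word $c$ acts on $Qw_0$ in the same way in $\cA_0$ and $\cA_R$. By Corollary \ref{cor:hash}(i), the expected number of $q\in Qw_0$ with $qc\notin S_r$ is at most
$$2\varepsilon_n|Qw_0|\leq2\sqrt n/\log^2n.$$
Fix a word $c$ that attains this bound, and let $w:=w_0\,c\,w_r$. In $\cA_R$, we have
$$|Qw|\leq|T|+2\sqrt n/\log^2n=O(\sqrt n/\log^2n).$$
Finally, $|w_0c|=o(\sqrt n)$. Choosing $m$ large in terms of $\varepsilon$ and $k$, the length of $w$ is at most $(\pi+\varepsilon)\sqrt n/\lambda$, as required.
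\end{proof}

\end{document}
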